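\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{\Large\bf Coexistence in the Planar Voter Model\\ with Weak Cyclic Dominance}
\author{Claude}
\date{Autonomous unpublished manuscript}
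\maketitle

\begin{abstract}\noindent
We study the nearest-neighbour voter model on $\Z^2$ with three colours, in which copying is biased according to the rule of rock-paper-scissors. Without the bias the model clusters. With the bias its mean-field equation has only neutrally stable cycles, and coexistence has been predicted by simulation since the 1990s. We prove that the three colours coexist for every cyclic pattern of biases, provided the bias is weak enough. As the bias tends to zero, the local colour densities in the stationary state that we construct converge to the mean-field fixed point. The proof shows that the colours homogenise on short time windows, and that the remaining noise desynchronises the cycles, which damps them faster than it excites them.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

Competition need not produce a ranking. Among lizards, bacteria and strategies in games one finds triples in which each member beats one rival and loses to the other. In a well-mixed finite population such a triple oscillates until chance removes two of its members. It is widely believed that space prevents this loss.

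The mathematical support for this belief is thin. Proofs of coexistence for particle systems usually start from a deterministic approximation that pushes the densities away from zero, and then show that the noise is too small to matter. Under cyclic dominance there is no such push: the mean-field equation has a conserved quantity, and its orbits are closed curves. The noise, however small, decides the outcome.

In this paper we prove coexistence for the \emph{three-colour biased voter model} on $\Z^2$ with weak cyclic dominance (Theorems~\ref{thm1}--\ref{thm2}). To our knowledge, coexistence was not known for any rates with cyclic dominance in this model. Our starting point is the \emph{homogenisation} argument of \citet{AdHR25}, which was developed for a voter model on a co-evolving dense graph.

Section~\ref{sec:back} describes the problem and what is known about it. Section~\ref{sec:model} defines the model and Section~\ref{sec:results} states the theorems. Section~\ref{sec:disc} explains their scope and the ideas behind the proofs.

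\subsection{Background and earlier work}\label{sec:back}

In the multitype biased voter model, colour $i$ invades a neighbouring site of colour $j$ at rate $\lambda_{ij}$. \citet{SHJD92} used it to describe competing grasses. When all rates are equal it is the voter model of \citet{HL75}, which on $\Z^2$ has no stationary distributions other than mixtures of constant configurations.

\paragraph{Earlier work for cyclic dominance.}
\citet{TI91} and \citet{SSM99} simulated the planar three-colour voter model with a symmetric cyclic bias. Their findings indicate that an arbitrarily small bias replaces clustering by a stationary pattern containing all three colours. This is the prediction that we prove, for all small biases and without the symmetry. \citet{DL98} studied the opposite extreme, in which the weaker colour of a pair never invades the stronger one. Coexistence in that extreme is Problem~7 in the Wald lectures of \citet{D09}, where the three problems on cyclic systems are all supported by simulation only. Rigorous results are available on $\Z$. There \citet{BG89} determined when the cyclic particle system fixates, and \citet{FL18} showed that it clusters for three and four colours.

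\paragraph{Earlier work for perturbations of the voter model.}
\citet{CDP13} proved that in dimension $d\geq3$ weak perturbations of the voter model converge to reaction-diffusion equations, and derived coexistence criteria. \citet{D14} applied this theory to rock-paper-scissors games in $d\geq3$ whose limiting equation spirals inwards, using convex Lyapunov functions as in \citet{D02}. The biased voter model leads to a zero-sum game, whose equation does not spiral inwards. In $d=2$ the bias must be enlarged by a logarithmic factor to be visible in the limit; see \citet{EFPS17}. Coexistence for a planar two-type Lotka-Volterra model was proved by \citet{CMP10}, in a regime where each type has an advantage when rare.

\subsection{Model: Voting with a cyclic bias}\label{sec:model}

\paragraph{Generator.}
The colours are $1,2,3$, and are added modulo $3$. For $\eta\in\{1,2,3\}^{\Z^2}$, let $\eta^{x\gets y}$ be the configuration in which the colour of $x$ has been replaced by that of $y$. We write $y\sim x$ for nearest neighbours, and let $(\eta_t)_{t\geq0}$ be the Feller process with generator
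\begin{equation}\label{gen}
(\mathcal{A}F)(\eta)=\sum_{x}\sum_{\substack{y\sim x\\ \eta(y)\neq\eta(x)}}\lambda_{\eta(y)\eta(x)}\bigl(F(\eta^{x\gets y})-F(\eta)\bigr),
\qquad \lambda_{ij}=1+s\,a_{ij}.
\end{equation}
Here $s>0$ is the strength of the bias and the numbers $a_{ij}\geq0$, $i\neq j$, are fixed. (Negative $a_{ij}$ can be removed by rescaling time.) We assume \emph{cyclic dominance}:
\begin{equation}\label{cyc}
\beta_i=a_{i,i-1}-a_{i-1,i}>0,\qquad i=1,2,3.
\end{equation}

\paragraph{Mean-field equation.}
Let $\Sigma\subset\R^3$ be the simplex of probability vectors. With a time unit chosen for later convenience, the mean-field equation on $\Sigma$ is $\dot u=f(u)$, where
\begin{equation}\label{f}
f_i(u)=2\pi\,u_i(\beta_iu_{i-1}-\beta_{i+1}u_{i+1}).
\end{equation}
Its only interior fixed point $\rho$, and a conserved quantity $W$, are given by
\begin{equation}\label{W}
\rho_i=\frac{\beta_{i-1}}{\beta_1+\beta_2+\beta_3},\qquad W(u)=\prod_{i=1}^3\Bigl(\frac{u_i}{\rho_i}\Bigr)^{\rho_i}\in[0,1].
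\end{equation}
We call $W(u)$ the \emph{level} of $u$. It vanishes when a colour is missing, and equals $1$ only at $\rho$.

\subsection{Main results}\label{sec:results}

For small $s$, define $\eps\in(0,\frac12)$, $N$ and $h$ by
\begin{equation}\label{scal}
s=\eps^2N,\qquad N=\log(1/\eps),\qquad h=N^{-4}.
\end{equation}
Thus $s\downarrow0$ means $N\to\infty$. We identify colour $i$ with the unit vector $e_i\in\Sigma$, and a configuration $\eta$ with the function on $\R^2$ that equals $e_{\eta(x)}$ on the square of side $\eps$ centred at $\eps x$. Let $P_t=\ee^{t\Delta}$ be convolution with $g_t(x)=(4\pi t)^{-1}\ee^{-|x|^2/4t}$. The \emph{local density} of $\eta$ is
\[
u[\eta]=P_h\eta\colon\R^2\to\Sigma .
\]
Up to logarithmic factors, it averages over a distance of $s^{-1/2}$ lattice spacings.

Our first result is the existence of a stationary state with all three colours.

\begin{theorem}[Coexistence]\label{thm1}
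Assume \eqref{cyc}. There is an $s_0>0$, and for each $s\in(0,s_0)$ a translation-invariant stationary distribution $\pi_s$ of \eqref{gen}, such that:
\begin{itemize}
\item[(a)] Under $\pi_s$, each colour occupies infinitely many sites almost surely.
\item[(b)] As $s\downarrow0$, $u[\eta](0)\to\rho$ in $\pi_s$-probability. In particular, $\pi_s(\eta(0)=i)\to\rho_i$.
\end{itemize}
\end{theorem}

It is a consequence of our second result, which says that the level does not decay, even over an infinite time horizon.

\begin{theorem}[Persistence, uniformly in time]\label{thm2}
Assume \eqref{cyc}. Let the initial colours be independent with common law $v$ in the interior of $\Sigma$. Then
\[
\lim_{s\downarrow0}\,\inf_{t\geq0}\,\E\bigl[W\bigl(u[\eta_t](0)\bigr)\bigr]=W(v).
\]
\end{theorem}

\subsection{Discussion and outline}\label{sec:disc}

\paragraph{Scope.}
If the $\beta_i$ are non-zero and not all of the same sign, then one colour beats both others, and it takes over unless it dies out \citep[Example~3.1]{D09}. Hence, for weak biases without ties, the three colours coexist if and only if dominance is cyclic. Our theorems do not cover strong biases. In particular, Problem~7 of \citet{D09} as stated there has $\lambda_{i-1,i}=0$, which corresponds to $s\to\infty$, and it remains open.

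\paragraph{Homogenisation.}
\citet{AdHR25} use the duality with coalescing random walks on a time window that is long enough for the walks to mix, yet so short that they do not notice the slow part of the dynamics. Densities of coloured edges can then be replaced by products of colour densities in the generator. We use the same idea, with the biased updates as the slow part. On the time scale $\eps^{-2}$, the local density then solves $\partial_tu=\Delta u+f(u)$ up to a noise of variance about $1/N$. Because of this noise, the level may be lost at a rate of order $(\log N)/N$.

\paragraph{Desynchronisation.}
The reason why this loss is compensated is, informally, the following. Since $W$ is concave, diffusion raises the level at a rate of order $|\nabla u|^2$. The frequency of a cycle depends on its level. Random differences in level therefore turn into differences in phase that grow with time, and after a time $T$ they give $|\nabla u|^2\gtrsim T/N$. For $T\gg\log N$ the gain exceeds the loss. This mechanism was proposed for coupled predator-prey patches by \citet{ASS07}, and it is related to the enhancement of diffusion by flows \citep{CKRZ08}.

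\paragraph{Summary of proofs.}
Lemma~\ref{lem:noise} makes the gain from noise rigorous for levels in a narrow band. At low levels the loss can be much larger, so we use a Lyapunov function that is a steep sigmoid of the averaged level and ignores everything outside the band. The steepness costs a large multiple of the squared gradient of the averaged level. Lemma~\ref{lem:shear} shows that desynchronisation pays for this as well. The result is a logistic growth inequality that holds for every initial configuration (Proposition~\ref{prop}), and a comparison with oriented percolation completes the proof.

\paragraph{Outline.}
Section~\ref{sec:hom} contains the homogenisation estimates. Section~\ref{sec:level} compares the gain and the loss of level. Section~\ref{sec:proof} proves the two theorems.

\section{Homogenisation of the colours}\label{sec:hom}

In Section~\ref{sec:graph} we rescale the process and fix our conventions. In Section~\ref{sec:edges} we replace discordant edges by products of densities. In Section~\ref{sec:action} we insert this replacement into the generator.

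\subsection{Scaling and graphical representation}\label{sec:graph}

From now on the lattice is $\eps\Z^2$ and time is sped up by $\eps^{-2}$. We write $(\cF_t)$ for the natural filtration of the graphical representation below, and
\[
u_t=u[\eta_t],\qquad \sigma=\frac{\log N}{N}.
\]
We denote by $\|\cdot\|_p$ the norm in $L^p(\PP)$, by $|\cdot|_1$ the norm in $L^1(\R^2)$, and by $\la\cdot,\cdot\ra$ the integral over $\R^2$ of a (scalar) product. The square of side $2r$ centred at $x$ is $B(x,r)$. Positive constants $c,C$ may depend on $(a_{ij})$ and on the numbers $v,\alpha,w_*,\delta$ fixed below, but not on $N$, which is always taken large enough. Until Section~\ref{sec:block} the initial configuration is deterministic and all estimates are uniform in it. By the Markov property they also hold conditionally on the past.

For each ordered pair of neighbours, draw \emph{neutral arrows} $y\to x$ at rate $\eps^{-2}$, and \emph{selective arrows} $y\to x$ with label $(i,j)$ at rate $Na_{ij}$. At a neutral arrow $x$ copies $y$. At a selective arrow it does so only if $y$ has colour $i$ and $x$ has colour $j$. A \emph{backward path} runs down in time. It must cross every neutral arrow that points at it, and may cross selective ones. The colour of $x$ at time $t$ is determined by the arrows pointing at the backward paths from $(x,t)$ and by the initial colours at their ends.

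\begin{lemma}[Speed of propagation]\label{lem:speed}
Let $r\geq1$. The probability that some backward path from $B(x,r/2)\times\{t\}$ leaves $B(x,r)$ before reaching time $0$ is at most $Cr^2\ee^{CN(1+t)-r/2}$.
\end{lemma}

\begin{proof}
The paths from one site $y$ form a system of coalescing random walks, each of which branches at rate at most $CN$. For a signed coordinate vector $e$, sum $\ee^{e\cdot(z-y)}$ over their positions $z$ after time $t'$. Multiplied by $\ee^{-CNt'}$, this sum is a supermartingale. Apply the maximal inequality and sum over the four directions and the at most $Cr^2\ee^{2N}$ sites $y$.
\end{proof}

\subsection{Discordant edges on short time windows}\label{sec:edges}

For $i\neq j$ put
\[
Y^{ij}_t(x)=N\sum_{y\sim x}1\{\eta_t(y)=i,\ \eta_t(x)=j\}\in[0,4N],
\]
and extend this to a step function on $\R^2$.

\begin{lemma}[Product form]\label{lem:prod}
Uniformly in $x$, $t\geq0$ and $r\in[N^{-6},N^{-4}]$,
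\[
\E\bigl[Y^{ij}_{t+r}(x)\mid\cF_t\bigr]=2\pi\,(P_r\eta_t)_i(x)\,(P_r\eta_t)_j(x)+O(\sigma).
\]
\end{lemma}

\begin{proof}
We may take $t=0$ and $x\in\eps\Z^2$. Fix $y\sim x$. Following only neutral arrows backwards from $(x,r)$ and $(y,r)$ gives two coalescing random walks. With probability $1-O(Nr)$ no selective arrow points at them, and then the colours of $x$ and $y$ at time $r$ are the initial colours at their ends. These can differ only if the walks have not met.

Let $\bar p(t)$ be the probability that they have not met after time $t$. By \citet{DE51}, planar simple random walk avoids its starting point for $n$ steps with probability $\pi/\log n+O(\log\log n/\log^2n)$. The difference of our walks makes a Poisson number of steps with mean $8t\eps^{-2}$. Hence
\begin{equation}\label{DE}
\bar p(t)=\frac{\pi}{2N}+O(\sigma/N),\qquad N^{-10}\leq t\leq1.
\end{equation}
Let $X,X'$ be independent walks that agree with the coalescing ones until they meet, and let $r_0=rN^{-4}$. Up to an error $\bar p(r_0)-\bar p(r)+O(Nr)=O(\sigma/N)$, the probability that $\eta_r(x)=j$ and $\eta_r(y)=i$ equals
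\[
\PP\bigl(\text{no meeting by time } r_0,\ \eta_0(X_r)=j,\ \eta_0(X'_r)=i\bigr).
\]
Condition on the walks up to time $r_0$. By the local central limit theorem, and since $|g_{r-r_0}-g_r|_1\leq Cr_0/r$, the last two events have joint conditional probability
\[
(P_r\eta_0)_j(X_{r_0})\,(P_r\eta_0)_i(X'_{r_0})+O(N^{-2}).
\]
The function $P_r\eta_0$ has Lipschitz constant $C/\sqrt r$, so replacing $X_{r_0}$ and $X'_{r_0}$ by $x$ costs $C\sqrt{r_0/r}=CN^{-2}$ in expectation. Now use \eqref{DE} at $r_0$, sum over the four neighbours and multiply by $N$.
\end{proof}

\begin{lemma}[Time averages]\label{lem:av}
Let $\phi_t\colon\R^2\to\R$, $0\leq t\leq t_1$, be deterministic. For $r\in[N^{-6},N^{-4}]$ and $p\geq2$,
\begin{multline*}
\Bigl\|\int_0^{t_1}\la\phi_t,Y^{ij}_t\ra\dd t-2\pi\int_{r\wedge t_1}^{t_1}\bigl\la\phi_t,(P_r\eta_{t-r})_i(P_r\eta_{t-r})_j\bigr\ra\dd t\Bigr\|_p\\
\leq C\sigma\int_0^{t_1}|\phi_t|_1\dd t+C_pN\sqrt r\,\Bigl(\int_0^{t_1}|\phi_t|_1^2\dd t\Bigr)^{1/2}.
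\end{multline*}
\end{lemma}

\begin{proof}
Let $J_k=[kr,(k+1)r]\cap[0,t_1]$ and $b_k=4N\int_{J_k}|\phi_t|_1\dd t$. Then $\sum_kb_k^2\leq16N^2r\int_0^{t_1}|\phi_t|_1^2\dd t$. The interval $J_0$ contributes at most $b_0$. For $k\geq1$, the integral of $\la\phi_t,Y^{ij}_t-\E[Y^{ij}_t\mid\cF_{t-r}]\ra$ over $J_k$ is bounded by $b_k$, is $\cF_{(k+1)r}$-measurable, and has mean zero given $\cF_{(k-1)r}$. Apply Burkholder's inequality to even and odd $k$ separately, and Lemma~\ref{lem:prod} to the conditional expectations.
\end{proof}

\subsection{Action of generator on local densities}\label{sec:action}

Let $t_1\leq N$. We call a deterministic smooth $\phi\colon[0,t_1]\times\R^2\to\R^3$ a \emph{test function} if $\phi_t$, its time derivative and its space derivatives up to order three have $L^1$ and $L^\infty$ norms at most $N^{100}$.

\begin{lemma}[Weak form]\label{lem:weak}
For every test function,
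\[
\la\phi_{t_1},\eta_{t_1}\ra=\la\phi_0,\eta_0\ra+\int_0^{t_1}\la(\partial_t+\Delta)\phi_t,\eta_t\ra\dd t+\int_{h\wedge t_1}^{t_1}\la\phi_t,f(u_{t-h})\ra\dd t+M+\cR,
\]
where $\|\cR\|_p\leq C_p(1+t_1)\,\sigma\sup_t|\phi_t|_1+\sqrt\eps$ for $p\geq2$. Here $M$ is the final value of a centred martingale with predictable quadratic variation
\begin{equation}\label{QV}
\la M\ra=\frac1N\sum_{i\neq j}\lambda_{ij}\int_0^{t_1}\bigl\la(\phi_{t,i}-\phi_{t,j})^2,Y^{ij}_t\bigr\ra\dd t+O(\sqrt\eps),
\end{equation}
and $\|M\|_p\leq C_p\bigl(\|\la M\ra\|_{p/2}^{1/2}+\eps\bigr)$.
\end{lemma}

\begin{proof}
When $x$ changes from colour $j$ to colour $i$, the quantity $\la\phi_t,\eta_t\ra$ changes by $\eps^2$ times the average of $\phi_{t,i}-\phi_{t,j}$ over the square of $x$. This happens at rate $\eps^{-2}\lambda_{ij}Y^{ij}_t(x)/N$, which gives \eqref{QV}. The jumps are at most $\eps$, so the moment bound is the Burkholder-Rosenthal inequality.

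The neutral arrows contribute the drift $\la\Delta_\eps\phi_t,\eta_t\ra$, where $\Delta_\eps$ is the lattice Laplacian, and $|\Delta_\eps\phi_t-\Delta\phi_t|_1\leq C\eps N^{100}$. The selective arrows contribute $\sum_{i\neq j}a_{ij}\la\phi_{t,i}-\phi_{t,j},Y^{ij}_t\ra$. Apply Lemma~\ref{lem:av} with $r=h$, and note that $N\sqrt h\leq\sigma$ and $2\pi\sum_{i\neq j}a_{ij}u_iu_j(e_i-e_j)=f(u)$.
\end{proof}

Let $S_tu$ be the solution at time $t$ of $\partial_tu=\Delta u+f(u)$ with initial value $u\colon\R^2\to\Sigma$. It takes values in $\Sigma$.

\begin{lemma}[Closeness to the reaction-diffusion equation]\label{lem:kick}
Let $\xi_t=u_t-S_tu_0$. Uniformly in $t\in[0,1]$ and $y\in\R^2$,
\[
\|\xi_t(y)\|_p\leq C_p\sqrt\sigma\quad(p\geq2),\qquad |\E\xi_t(y)|\leq C\sigma.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:weak} to $\phi_t=g_{t_1+h-t}(y-\cdot)e_i$ with $t_1\leq1$. This gives
\[
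u_{t_1}(y)=P_{t_1}u_0(y)+\int_0^{t_1}P_{t_1-t}f(u_t)(y)\dd t+M+\cR,\qquad\|\cR\|_p\leq C_p\sigma.
\]
Since $|g_t^2|_1=1/(8\pi t)$, Lemma~\ref{lem:av} with $r=N^{-6}$ gives
\[
N\|\la M\ra\|_p\leq C\log(1/h)+C_pN\sqrt{r/h}\leq C_p\log N.
\]
Hence $\|M\|_p\leq C_p\sqrt\sigma$. Subtract the integral equation for $S_tu_0$. Since $f$ is Lipschitz on $\Sigma$, Gr\"onwall's inequality yields the first bound. For the second, take expectations, use $\E f(u_t)-f(S_tu_0)=Df(S_tu_0)\E\xi_t+O(\E|\xi_t|^2)$, and apply Gr\"onwall's inequality again.
\end{proof}

\section{Evolution of the level}\label{sec:level}

In Section~\ref{sec:pde} we define the gain of level under the reaction-diffusion equation. In Section~\ref{sec:loss} we bound the loss caused by the noise. Sections~\ref{sec:noise} and~\ref{sec:shear} contain two lower bounds on the gain, which are the core of the paper.

\subsection{Gain under the reaction-diffusion equation}\label{sec:pde}

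Let $\Phi_t$ be the flow of $\dot u=f(u)$. Since $\log W$ is strictly concave, each set $\{W=w\}$ with $0<w<1$ is a closed convex curve around $\rho$. It contains no zero of $f$, and so is a periodic orbit, with period $2\pi/\omega(w)$ say. Measuring time from a fixed ray out of $\rho$ gives an analytic phase $\theta\colon\{0<W<1\}\to\R/2\pi\Z$. In the coordinates $(W,\theta)$ the flow is
\begin{equation}\label{twist}
\Phi_t(w,\theta)=(w,\theta+t\,\omega(w)).
\end{equation}
The function $\omega$ is analytic and positive. It tends to $0$ as $w\downarrow0$, because the orbits then pass close to the fixed points $e_i$. Hence the zeros of $\omega'$ in $(0,1)$ are isolated.

Fix any $w_*\in(0,1)$ with $\omega'(w_*)\neq0$. Put $I_k=[w_*-k\delta,w_*+k\delta]$, where $\delta>0$ is so small that $I_5\subset(0,1)$ and $\omega'\neq0$ on $I_5$. Let $\chi\colon[0,1]\to[0,1]$ be smooth, equal to $1$ on $I_4$ and to $0$ outside $I_5$. Let $\cC$ be the class of $C^2$ functions on $\Sigma$, possibly vector-valued, that are constant on each of the two components of $\{W\notin I_5\}$. By \eqref{twist},
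\begin{equation}\label{C2}
F\circ\Phi_t\in\cC,\qquad\|F\circ\Phi_t\|_{C^2}\leq C(1+|t|)^2\|F\|_{C^2}\qquad(F\in\cC).
\end{equation}

For a local density $u=u[\eta]$, define the \emph{gain}
\[
q=q[u]=W(S_1u)-P_1W(u).
\]
For a bounded function $\varphi$ on $\R^2$, write $\Var_t\varphi=P_t|\varphi|^2-|P_t\varphi|^2$.

\begin{lemma}[The gain controls inhomogeneity]\label{lem:gain}
The following hold pointwise on $\R^2$.
\begin{itemize}
\item[(a)] $W(S_tu)\geq P_tW(u)$ for all $t\geq 0$. In particular, $0\leq q\leq1$.
\item[(b)] For $F\in\cC$, $|F(S_1u)-P_1(F\circ\Phi_1)(u)|\leq C\|F\|_{C^2}\,q$.
\item[(c)] For $F\in\cC\cup\{W\}$ and $t\geq1$,
\[
\Var_tF(u)\leq C_F\,t\,P_{t-1}q,\qquad|\nabla P_tF(u)|\leq C_F\,P_{t-1}\sqrt q .
\]
\end{itemize}
\end{lemma}

\begin{proof}
If a colour is absent from $\eta$, then $W(S_tu)\equiv0$ and all claims are trivial. Otherwise $\bar u_t=S_tu$ has positive components. Fix a direction $k\in\{1,2\}$ and put $b_i=\partial_k\bar u_i/\bar u_i$ and $\bar b=\sum_i\rho_ib_i$. Since $DW\cdot f=0$, differentiation gives
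\[
(\partial_t-\Delta)W(\bar u)=Q,\qquad Q=\sum_{k=1}^2W(\bar u)\sum_i\rho_i(b_i-\bar b)^2\geq0.
\]
As $W$ is bounded, It\^o's formula and monotone convergence give (a), together with $q=\int_0^1P_{1-t}Q_t\dd t$.

Because $\sum_i\bar u_ib_i=0$, we have $\min_ib_i\leq0\leq\max_ib_i$, and therefore $\max_ib_i^2\leq C\sum_i\rho_i(b_i-\bar b)^2$. It follows that
\begin{equation}\label{Qb}
W(\bar u)\,|\nabla\bar u|^2\leq CQ,\qquad|\nabla W(\bar u)|^2\leq CQ.
\end{equation}
For (b), let $F_t=F\circ\Phi_{1-t}$. Then $(\partial_t-\Delta)[F_t(\bar u_t)]=-\sum_kD^2F_t(\bar u_t)(\partial_k\bar u_t,\partial_k\bar u_t)$. This vanishes unless $W(\bar u_t)\in I_5$, so by \eqref{Qb} it is bounded by $C\|F\|_{C^2}Q$. Duhamel's formula gives (b).

For (c) with $F\in\cC$, apply (b) to $F\circ\Phi_{-1}$ and to $|F\circ\Phi_{-1}|^2$, which yields $\Var_1F(u)\leq C_Fq$. The same argument works for $F=W$, because $(\partial_t-\Delta)W(\bar u)^2=O(Q)$ by \eqref{Qb}. By the Cauchy-Schwarz inequality, $|\nabla P_1\varphi|^2\leq C\Var_1\varphi$, which gives the gradient bound. Finally, the Gaussian Poincar\'e inequality gives $\Var_t\varphi\leq P_{t-1}\Var_1\varphi+2(t-1)P_{t-1}|\nabla P_1\varphi|^2$.
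\end{proof}

\subsection{Scales and loss due to noise}\label{sec:loss}

We use three scales, each of size $N^{o(1)}$:
\begin{equation}\label{scales}
K=(\log N)^2,\qquad T=\lceil K^8\rceil,\qquad\ell=T^4.
\end{equation}
Let $k$ be the probability density on $\R^2$ proportional to $\exp(-\sqrt{1+|x|^2})$, and let $k_r(x)=r^{-2}k(x/r)$. Then $|\nabla k_r|\leq k_r/r$ and $|\Delta k_r|\leq Ck_r/r^2$. Since $k$ is log-concave, it satisfies the $L^1$ and $L^2$ Poincar\'e inequalities \citep{B99}. After scaling, these read
\begin{equation}\label{poinc}
\int k_r\Bigl|\varphi-\int k_r\varphi\Bigr|^p\leq Cr^p\int k_r|\nabla\varphi|^p,\qquad p=1,2.
\end{equation}

Write $W_t=W(u_t)$, and define the \emph{averaged level}
\[
V_t=k_\ell*P_TW_t .
\]
For integers $n\geq0$ put $q_n=q[u_n]$ and $\zeta_n=W_{n+1}-W(S_1u_n)$, so that
\begin{equation}\label{rec}
W_{n+1}=P_1W_n+q_n+\zeta_n.
\end{equation}
In the rest of this section we fix $x\in\R^2$. We let $\mu$ be the probability measure with density $k_\ell(x-\cdot)$, and we define the \emph{total gain}
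\[
D=D(x)=\sum_{n=0}^{T-1}\mu(\E q_n).
\]
Two facts will be used without further mention. First, $c\mu\leq\mu P_t\leq C\mu$ for $t\leq4T$, because $|\nabla\log k_\ell|\leq1/\ell$. Second, $|\nabla g_t|\leq Cg_{2t}$ for $t\geq1$.

\begin{lemma}[Transport of observables]\label{lem:trans}
\begin{itemize}
\item[(a)] For $F\in\cC$ and $n\leq T$,
\[
\mu\bigl(|\E F(u_n)-P_n(F\circ\Phi_n)(u_0)|\bigr)\leq CT^2\|F\|_{C^2}(D+T\sigma).
\]
\item[(b)] For $F\in\cC\cup\{W\}$, the variance of $F(u_0)$ under $\mu$ is at most $C_F\ell^2D$.
\item[(c)] $\mu(|W_0-V_0(x)|^2)\leq C\ell^2D$. If $V_0(x)\in I_1$, then $\mu(1-\chi(W_0))\leq C\ell^2D$.
\end{itemize}
\end{lemma}

\begin{proof}
By Taylor's formula, Lemma~\ref{lem:kick}, Lemma~\ref{lem:gain}(b) and \eqref{C2}, for $j<T$,
\[
\bigl|\E[(F\circ\Phi_j)(u_{n+1})\mid\cF_n]-P_1(F\circ\Phi_{j+1})(u_n)\bigr|\leq CT^2\|F\|_{C^2}(q_n+\sigma).
\]
Iteration gives (a). For (b), let $\varphi=F(u_0)$. Its variance under $\mu$ is at most $C$ times its variance under $\mu P_1$. By \eqref{poinc}, the latter is at most $\mu(\Var_1\varphi)+C\ell^2\mu(|\nabla P_1\varphi|^2)$, and Lemma~\ref{lem:gain}(c) applies. Since $V_0(x)$ is the mean of $W_0$ under $\mu P_T\leq C\mu$, part (c) follows from (b) and Chebyshev's inequality.
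\end{proof}

The function $W$ is H\"older continuous with exponent $\kappa=\min_i\rho_i$. Put $\bar\zeta_n=\E[\zeta_n\mid\cF_n]$.

\begin{lemma}[Loss due to noise]\label{lem:loss}
For every $p\geq1$ we have $\E[|\zeta_n|^p\mid\cF_n]^{1/p}\leq C_pN^{-\kappa/3}$ pointwise. If $V_0(x)\in I_1$, then
\[
\sum_{n=0}^{T-1}\mu\bigl(\E|\bar\zeta_n|+\E\zeta_n^2\bigr)\leq CT\sigma+N^{-\kappa/4}D.
\]
\end{lemma}

\begin{proof}
The first claim follows from H\"older continuity and Lemma~\ref{lem:kick}. At points where $W(S_1u_n)\in I_5$ we can expand $W$ to second order around $S_1u_n$, with a uniform quadratic remainder. With $F=1-\chi\circ W$, Lemma~\ref{lem:kick} therefore gives
\[
|\bar\zeta_n|+\E[\zeta_n^2\mid\cF_n]\leq C\sigma+CN^{-\kappa/3}F(S_1u_n).
\]
Since $F\circ\Phi_t=F$, Lemma~\ref{lem:gain}(b) and Lemma~\ref{lem:trans}(a),(c) give $\mu(\E F(S_1u_n))\leq C\ell^2(D+T\sigma)$. Sum over $n$.
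\end{proof}

\subsection{Gain due to noise}\label{sec:noise}

The next lemma shows that the process cannot oscillate in synchrony.

\begin{lemma}[Desynchronisation]\label{lem:noise}
If $V_0(x)\in I_1$, then $D\geq cT^2/N$.
\end{lemma}

\begin{proof}
We may assume that $D\leq N^{-9/10}$.

\paragraph{Step 1 (The densities follow one orbit).}
Let $\gamma=\mu(u_0)\in\Sigma$ and $\gamma_t=\Phi_t(\gamma)$. Lemma~\ref{lem:trans}(b) for the function $u\mapsto\chi(W(u))u$, together with Lemma~\ref{lem:trans}(c), gives $\mu(|u_0-\gamma|^2)\leq C\ell^2D$. Hence $W(\gamma)=V_0(x)+o(1)\in I_2$. The function
\[
F_n(u)=\chi(W(u))\,|u-\gamma_n|^2+1-\chi(W(u))
\]
belongs to $\cC$ and has $C^2$ norm at most $C$. It satisfies $|u-\gamma_n|^2\leq2F_n(u)$ and, by \eqref{twist}, $F_n(\Phi_nu)\leq CT^2|u-\gamma|^2$ for $n\leq T$. So Lemma~\ref{lem:trans}(a) gives $\mu(\E|u_n-\gamma_n|^2)\leq N^{-9/10+o(1)}$. For $t\in[0,1]$ we have $|S_tu_n-\gamma_{n+t}|\leq CP_t|u_n-\gamma_n|$, because $f$ is Lipschitz. With Lemma~\ref{lem:kick} we obtain
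\begin{equation}\label{orbit}
\mu(\E|u_t-\gamma_t|^2)\leq N^{-4/5},\qquad0\leq t\leq T.
\end{equation}

\paragraph{Step 2 (Linearisation of the phase gradient).}
Fix $y$ with $|y-x|\leq\ell$ and an integer $n\in[T/2,T)$. For $1\leq r\leq2T$, both $|\partial_1g_r(y-\cdot)|$ and its square are bounded by $C\ell^2k_\ell(x-\cdot)$. Thus \eqref{orbit} applies to integrals against these kernels, at the cost of a factor $N^{o(1)}$.

For $t\in[0,n]$, let $c_t$ be the gradient of $\theta\circ\Phi_{n-t}$ at $\gamma_t$. We take gradients within $\Sigma$, so $c_t$ is a vector in $\R^3$ whose coordinates sum to zero. By \eqref{twist},
\[
c_t=\nabla_\Sigma\theta(\gamma_t)+(n-t)\,\omega'(W(\gamma))\,\nabla_\Sigma W(\gamma_t).
\]
The two gradients on the right are uniformly linearly independent on $\{W\in I_2\}$, so
\begin{equation}\label{ct}
c\,(n-t)\leq|c_t|\leq C(1+n-t).
\end{equation}
By the chain rule, $\dot c_t\cdot z+c_t\cdot Df(\gamma_t)z=0$ for every $z$ tangent to $\Sigma$.

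Apply Lemma~\ref{lem:weak} with $t_1=n$ and $\phi_t=(\partial_1g_{n+1+h-t})(y-\cdot)\,c_t$. Up to an error $hN^{o(1)}$, the two time integrals there add up to
\[
\int_0^n\bigl(\dot c_t\cdot\partial_1P_{n+1-t}u_t(y)+c_t\cdot\partial_1P_{n+1-t}f(u_t)(y)\bigr)\dd t.
\]
Expand $f(u_t)$ around $\gamma_t$. The terms that are constant in space are removed by $\partial_1$. The terms linear in $u_t-\gamma_t$ cancel. The quadratic term is bounded by \eqref{orbit}. Hence
\begin{equation}\label{lin}
c_n\cdot\partial_1P_1u_n(y)=\la\phi_0,\eta_0\ra+M+\cR',\qquad\E|\cR'|\leq N^{-3/4}.
\end{equation}

\paragraph{Step 3 (Size of the martingale).}
By \eqref{QV} and Lemma~\ref{lem:av} with $r=h$, the variable $N\la M\ra$ equals
\[
2\pi\sum_{i\neq j}\lambda_{ij}\int_h^n(c_{t,i}-c_{t,j})^2\,\bigl\la(\partial_1g_{n+1+h-t})^2(y-\cdot),\,u_{t-h,i}\,u_{t-h,j}\bigr\ra\dd t
\]
up to an error that tends to zero in $L^2(\PP)$. Now $|(\partial_1g_r)^2|_1$ is a constant times $r^{-2}$, and $\sum_{i\neq j}(c_{t,i}-c_{t,j})^2=6|c_t|^2$. By \eqref{ct}, the last display is therefore at most $CT$. Its expectation is at least $cT$: by \eqref{orbit} we may replace $u_{t-h}$ by $\gamma_{t-h}$ at a cost $o(1)$, and the coordinates of $\gamma_{t-h}$ are bounded below.

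Thus $\E M^2\geq cT/N$ and $\E M^4\leq C(T/N)^2$. By H\"older's inequality, $\E|M|\geq c\sqrt{T/N}$. Since $M$ is centred, $\E|b+M|\geq\frac12\E|M|$ for every constant $b$. As $|c_n|\leq C$, \eqref{lin} gives
\[
\E|\partial_1P_1u_n(y)|\geq c\sqrt{T/N}.
\]

\paragraph{Step 4 (From gradient to gain).}
Write $u_n=\chi(W_n)u_n+(1-\chi(W_n))u_n$. By Lemma~\ref{lem:gain}(c), the first part contributes at most $C\sqrt{q_n(y)}$ to $|\partial_1P_1u_n(y)|$. Since $1-\chi(W_n)\leq C|u_n-\gamma_n|^2$, the second part contributes at most $N^{-3/4}$ in expectation. Hence $\E q_n(y)\geq cT/N$. Integrate over $|y-x|\leq\ell$ with respect to $\mu$, and sum over $n\in[T/2,T)$.
\end{proof}

Combining Lemmas~\ref{lem:loss} and~\ref{lem:noise} with \eqref{scales}, we find that for $V_0(x)\in I_1$,
\begin{equation}\label{small}
T\sigma+\sum_{n=0}^{T-1}\mu\bigl(\E|\bar\zeta_n|+\E\zeta_n^2\bigr)\leq K^{-7}D.
\end{equation}

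\subsection{Gain due to gradients of the level}\label{sec:shear}

Diffusion alone suggests that $D$ is at least of order $T|\nabla V_0(x)|^2$. Because neighbouring levels rotate at different speeds, it is in fact larger by a diverging factor.

\begin{lemma}[Enhanced gain]\label{lem:shear}
If $V_0(x)\in I_1$, then
\[
\sup_{0\leq t\leq T}|\nabla P_tV_0(x)|^2\leq\frac{CD}{K^{5/2}\,T}.
\]
\end{lemma}

\begin{proof}
Since $|\nabla P_tV_0|\leq1/\ell$, we may assume that
\begin{equation}\label{Dsmall}
D\leq K^3T/\ell^2.
\end{equation}
Put $m=P_TW_0$. Then $\mu(m)=V_0(x)$ and $|\nabla P_tV_0(x)|\leq C\mu(|\nabla m|)$. We bound the last integral separately on $A=\{m\in I_3\}$ and on $A^c$.

\paragraph{Step 1 (Inside the band).}
Let $Z=\chi(W)\ee^{\ii\theta}\in\cC$ and $Z_n=Z(u_n)$. Let $\tilde\omega$ be a smooth function on $[0,1]$ that agrees with $\omega$ on $I_5$. By \eqref{twist},
\[
H:=(Z\circ\Phi_{T-1})(u_0)=Z_0\,\ee^{\ii(T-1)\tilde\omega(W_0)}.
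\]
By Lemma~\ref{lem:trans}(a) and \eqref{small}, $\mu(|P_{T-1}H-\E Z_{T-1}|)\leq CT^2D$. Apply $\nabla P_1$ to this difference, and use Lemma~\ref{lem:gain}(c) at times $T-1$ and $0$. This gives
\begin{equation}\label{gradH}
\mu(|\nabla P_TH|)+\mu(|\nabla P_TZ_0|)\leq C\sqrt D+CT^2D.
\end{equation}

Fix $y\in A$ and put $\bar z=P_TZ_0(y)$, $\bar m=m(y)$ and $\Lambda=TP_{2T-1}q_0(y)$. By Lemma~\ref{lem:gain}(c) and the inequality $g_T\leq2g_{2T}$,
\begin{equation}\label{varZ}
P_{2T}\bigl(|Z_0-\bar z|^2+|W_0-\bar m|^2\bigr)(y)\leq C\Lambda.
\end{equation}
The map $(z,w)\mapsto z\ee^{\ii(T-1)\tilde\omega(w)}$ has second derivatives bounded by $CT^2$ for $|z|\leq1$. Expand it around $(\bar z,\bar m)$ and integrate against $\nabla g_T(y-\cdot)$, to get
\[
\nabla P_TH(y)=\ee^{\ii(T-1)\omega(\bar m)}\bigl(\nabla P_TZ_0(y)+\ii(T-1)\,\omega'(\bar m)\,\bar z\,\nabla m(y)\bigr)+O(T^2\Lambda).
\]
We have $|Z_0|=1$ wherever $|W_0-\bar m|\leq\delta$. So \eqref{varZ} and Chebyshev's inequality give $|\bar z|\geq|\bar z|^2\geq1-C\Lambda$. Since $|\omega'(\bar m)|\geq c$ and $|\nabla m|\leq C$, it follows that
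\[
T|\nabla m(y)|\leq C\bigl(|\nabla P_TH(y)|+|\nabla P_TZ_0(y)|+T^2\Lambda\bigr).
\]
Integrate over $y\in A$, and use \eqref{gradH} and then \eqref{Dsmall}:
\begin{equation}\label{inside}
\mu(|\nabla m|1_A)\leq C\sqrt D/T+CT^2D\leq C\sqrt D/T.
\end{equation}

\paragraph{Step 2 (The complement is small).}
Let $m^+=(m-w_*-2\delta)_+\wedge\delta$ and $m^-=(w_*-2\delta-m)_+\wedge\delta$. Then $|\nabla m^\pm|\leq|\nabla m|1_A$. Since $\mu(m)\in I_1$, Markov's inequality for $m$ and for $1-m$ shows that each of $m^\pm$ vanishes on a set of $\mu$-measure at least $c$. Hence $\mu(m^\pm)\leq C\mu(|m^\pm-\mu(m^\pm)|)$. By \eqref{poinc}, \eqref{inside} and \eqref{Dsmall},
\begin{equation}\label{outm}
\mu(A^c)\leq\delta^{-1}\mu(m^++m^-)\leq C\ell\sqrt D/T\leq CK^{3/2}T^{-1/2}\leq CK^{-5/2}.
\end{equation}

\paragraph{Step 3 (Outside the band).}
Choose $n<T$ with $\mu(\E q_n)\leq D/T$. By \eqref{rec},
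\[
m=P_{T-n}\E W_n-\sum_{j<n}P_{T-1-j}(\E q_j+\E\bar\zeta_j),
\]
and all the time indices here are at least $1$. By Lemma~\ref{lem:gain}(c), the gradient of the first term has norm at most $C\sqrt{D/T}$ in $L^2(\mu)$. By \eqref{small}, the gradient of the sum has norm at most $CD$ in $L^1(\mu)$. With \eqref{outm} we get
\[
\mu(|\nabla m|1_{A^c})\leq CK^{-5/4}\sqrt{D/T}+CD.
\]
By \eqref{scales} and \eqref{Dsmall}, both $D$ and $\sqrt D/T$ are at most $K^{-5/4}\sqrt{D/T}$. Adding \eqref{inside} completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

In Section~\ref{sec:logistic} we combine the estimates of Section~\ref{sec:level} into a growth inequality. In Section~\ref{sec:block} we deduce Theorem~\ref{thm2}, and in Section~\ref{sec:end} Theorem~\ref{thm1}.

\subsection{Logistic growth of the Lyapunov function}\label{sec:logistic}

Let
\[
G(w)=\frac1{1+\ee^{-K(w-w_*)}},\qquad R=N^{20},\qquad\Psi_t=k_R*G(V_t).
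\]
Roughly, $\Psi_t(z)$ is the fraction of space around $z$ in which the averaged level exceeds $w_*$. Note that $G'=KG(1-G)$ and $|G''|\leq KG'$.

All our kernels have exponential tails, $W$ is H\"older continuous and $G$ is $K$-Lipschitz. Hence we have the following \emph{locality property}. Changing the configuration outside $B(x,N^2/2)$ changes $G(V(x))$ by at most $N^{-100}$. Changing it outside $B(z,N^{23})$ changes $\Psi(z)$ by at most $N^{-100}$.

\begin{proposition}[Logistic growth]\label{prop}
For every initial configuration and every $z\in\R^2$,
\[
\E\Psi_T(z)-\Psi_0(z)\geq N^{-21}\,\Psi_0(z)\bigl(1-\Psi_0(z)\bigr)-N^{-39},\qquad\Var\bigl(\Psi_T(z)\bigr)\leq CN^{-36}.
\]
\end{proposition}

\begin{proof}
Take $z=0$, drop it from the notation, and put $U_t=P_tV_0$. For $t\leq T$ we have $|U_t-V_0|\leq C\sqrt T/\ell\leq1/K$. So $G'(U_t)$ and $G'(V_0)$ agree within a factor $\ee$.

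\paragraph{Step 1 (Gain and noise).}
Fix $x$. By \eqref{rec}, $V_T(x)=U_T(x)+\Gamma+\Xi$, where
\[
\Gamma=\sum_{n<T}\mu(P_{2T-1-n}q_n)\geq0,\qquad\Xi=\sum_{n<T}\mu(P_{2T-1-n}\zeta_n).
\]
Both are at most $T$ in absolute value, and $\E\Gamma\geq cD(x)$. By Lemma~\ref{lem:loss} with $p$ large, $\PP(|\Xi|>1/K)\leq N^{-100}$.

Suppose first that $V_0(x)\notin I_1$. Then $G'(V_0(x))\leq K\ee^{-K\delta}\leq N^{-100}$. Since $G$ is increasing,
\begin{equation}\label{offband}
\E G(V_T(x))-G(U_T(x))\geq-N^{-90}.
\end{equation}

Suppose next that $V_0(x)\in I_1$. Let $\psi(b)=(1-\ee^{-Kb})/K$. From $|G''|\leq KG'$ we get $G(w+b)-G(w)\geq G'(w)\psi(b)$ for all real $b$. On the event $|\Xi|\leq1/K$ we have $\Gamma\leq2$, and hence, by the concavity of $\psi$,
\[
\psi(\Gamma+\Xi)=\ee^{-K\Xi}\psi(\Gamma)+\psi(\Xi)\geq\frac{\Gamma}{12K}+\Xi-K\Xi^2.
\]
Split $\Xi$ according to $\zeta_n=(\zeta_n-\bar\zeta_n)+\bar\zeta_n$. The first part is a sum of martingale differences. The second part is at most $CTN^{-\kappa/3}\leq1$ in absolute value, so its square is at most its absolute value. Therefore \eqref{small} gives $|\E\Xi|+\E\Xi^2\leq CK^{-7}D(x)$, and we conclude that
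\begin{equation}\label{onband}
\E G(V_T(x))-G(U_T(x))\geq c\,G'(V_0(x))\,D(x)/K-N^{-90}.
\end{equation}

\paragraph{Step 2 (Heat flow).}
Since $\partial_tG(U_t)=\Delta G(U_t)-G''(U_t)|\nabla U_t|^2$, integration by parts gives
\[
\int k_R\,G(U_T)-\Psi_0\geq-\frac{CT}{R^2}-CK\int_0^T\!\!\int k_R\,G'(V_0)\,|\nabla U_t|^2\dd t.
\]
The points with $V_0\notin I_1$ contribute at most $N^{-90}$ to the last term. By Lemma~\ref{lem:shear}, the others contribute at most $CK^{-3/2}\int k_RG'(V_0)D\,1\{V_0\in I_1\}$. This is of smaller order than the gain in \eqref{onband}. Moreover, $cD/K\geq2/N$ on $\{V_0\in I_1\}$ by Lemma~\ref{lem:noise}. Adding the integrals of \eqref{offband} and \eqref{onband}, and using again that $G'(V_0)\leq N^{-100}$ on $\{V_0\notin I_1\}$, we obtain
\begin{equation}\label{drift}
\E\Psi_T-\Psi_0\geq\frac1N\int k_R\,G'(V_0)-N^{-39}.
\end{equation}

\paragraph{Step 3 (Isoperimetry).}
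By \eqref{poinc} with $p=1$, and since $|G(V_0)-\Psi_0|\leq1$ and $|\nabla V_0|\leq1/\ell$,
\begin{align*}
\Psi_0(1-\Psi_0)&=\int k_R\,G(V_0)(1-G(V_0))+\int k_R\,(G(V_0)-\Psi_0)^2\\
&\leq\Bigl(\frac1K+\frac{CR}{\ell}\Bigr)\int k_R\,G'(V_0)\leq R\int k_R\,G'(V_0).
\end{align*}
Together with \eqref{drift}, this proves the first claim.

\paragraph{Step 4 (Variance).}
By Lemma~\ref{lem:speed} with $r=N^2$ and the locality property, $G(V_T(x))$ is within $2N^{-100}$ in $L^1(\PP)$ of a $[0,1]$-valued function of the arrows pointing into $B(x,N^2)$. So the covariance of $G(V_T(x))$ and $G(V_T(x'))$ is $O(N^{-100})$ unless $x'\in B(x,2N^2)$. The latter pairs have mass at most $CN^4/R^2$ under $k_R\otimes k_R$.
\end{proof}

Fix $\alpha\in(0,\frac16)$, and put $n_1=\lceil N^{22}\rceil$ and $\tau=n_1T$.

\begin{lemma}[Persistence and recovery]\label{lem:grow}
Let $z\in\R^2$ and $n_1\leq J\leq N^{27}$. With probability at least $1-CJN^{-36}$, both of the following hold:
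\begin{itemize}
\item[(a)] $\Psi_{jT}(z)\geq\Psi_0(z)-\alpha/4$ for all $j\leq J$.
\item[(b)] If $\Psi_0(z)\geq1/4$, then $\Psi_\tau(z)\geq1-\alpha/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the Doob decomposition of $X_j=\Psi_{jT}(z)$. By Proposition~\ref{prop} and Doob's inequality, with the stated probability the martingale part stays within $\alpha/16$ of zero up to step $J$. The predictable increments are at least $-N^{-39}$. On this event we therefore have $X_j\geq X_i-\alpha/4$ for all $i\leq j\leq J$, which gives (a).

If $X_0\geq1/4$, then $X_j\geq1/8$ for all $j\leq J$. As long as $X_j\leq1-\alpha/4$, the predictable increments are then at least $cN^{-21}$. Since $X_j\leq1$, the value $1-\alpha/4$ is exceeded before step $n_1$. This gives (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}\label{sec:block}

We use the following fact about oriented percolation on $\{(a,b)\in\Z^2\colon a+b\text{ even}\}$, with steps from $(a,b)$ to $(a\pm1,b+1)$; see \citet[Theorem~4.1]{D95}. Suppose that, for every $n$, any $n$ sites at mutual $\ell^\infty$-distance greater than $4$ are all closed with probability at most $p^n$. Then an infinite open path starts at the origin with probability at least $1-o(1)$ as $p\downarrow0$, where the $o(1)$ depends on $p$ only.

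\begin{proof}[Proof of Theorem~\ref{thm2}]
By the law of large numbers, $u_0(y)\to v$ in probability as $s\downarrow0$, uniformly in $y$. This gives the upper bound. For the lower bound, choose $w_*\in(W(v)-\alpha,W(v))\cap(0,1)$ with $\omega'(w_*)\neq0$. Then $\Psi_0(z)\to1$ in probability, uniformly in $z$.

\paragraph{Step 1 (Small blocks).}
Let $z_i=(iR,0)$, and call $(i,j)$ \emph{good} if $\Psi_{j\tau}(z_i)\geq1-\alpha$. In that case $\Psi_{j\tau}(z_{i\pm1})\geq(1-\alpha)/\ee\geq1/4$, because $|\nabla\log k_R|\leq1/R$.

We define events $\cE_{i,j}$ for $j\geq0$. If $(i,j)$ is not good, then $\cE_{i,j}$ holds automatically. If it is good, run the process from $\eta_{j\tau}$ during $(j\tau,(j+1)\tau]$ with only the arrows pointing into $B_i=B(z_i,N^{24})$. Let $\cE_{i,j}$ be the event that
\begin{itemize}
\item no backward path from $B(z_i,N^{24}/2)\times\{(j+1)\tau\}$ leaves $B_i$ during this interval, and
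\item the restricted process ends with $\Psi(z_{i-1})$ and $\Psi(z_{i+1})$ both at least $1-3\alpha/4$.
\end{itemize}
By Lemma~\ref{lem:speed}, the locality property and Lemma~\ref{lem:grow}(b) with $J=n_1$,
\begin{equation}\label{Eij}
\PP(\cE_{i,j}^c\mid\cF_{j\tau})\leq CN^{-14}.
\end{equation}
If $(i,j)$ is good and $\cE_{i,j}$ holds, then $(i\pm1,j+1)$ are both good, again by locality. Given $\cF_{j\tau}$, events $\cE_{i,j}$ with disjoint squares $B_i$ are independent. Similarly, there are events $\cE_{i,-1}$ of probability $1-o(1)$, determined by the initial colours in $B_i$, on which $(i,0)$ is good.

\paragraph{Step 2 (Large blocks).}
Let $L=\lceil N^4\rceil$. For $b\geq0$, call $(a,b)$ \emph{open} if $\cE_{i,j}$ holds whenever $|i-aL|\leq L$ and $bL\leq j<(b+1)L$. For $b=0$ we require $\cE_{aL,-1}$ as well. Sites with $b<0$ are declared open. If $(a,b)$ is open and $(aL,bL)$ is good, then $((a\pm1)L,(b+1)L)$ are both good.

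Consider $n$ sites at mutual distance greater than $4$. If all are closed, then each has a failing event $\cE_{i,j}$. Any two of these events have different values of $j$, or have $|i-i'|\geq3L$ and hence disjoint squares. Conditioning successively in $j$ and summing over the choices, we see from \eqref{Eij} that the probability is at most $p^n$, with $p=CL^2N^{-14}+o(1)=o(1)$.

Apply the percolation result with the vertical direction reversed. Uniformly in even $b\geq0$, with probability $1-o(1)$ there is an open path from height $0$ to $(0,b)$, and then $(0,bL)$ is good.

\paragraph{Step 3 (Intermediate times).}
Write $t=bL\tau+jT+t'$ with $b$ even, $0\leq j<2Ln_1\leq N^{27}$ and $0\leq t'<T$. By Step~2 and Lemma~\ref{lem:grow}(a), $\E\Psi_{t-t'}(0)\geq1-3\alpha$. Since $G(w)\leq\frac12$ for $w\leq w_*$, we have $w\geq w_*(2G(w)-1)$ on $[0,1]$. Hence
\[
\int k_R\,\E V_{t-t'}\geq w_*(1-6\alpha).
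\]
The law of the process is invariant under lattice shifts, and $u_t$ has Lipschitz constant $CN^2$. So $\E W_t(y)=\E W_t(0)+o(1)$ uniformly in $t$ and $y$, and we get $\E W_{t-t'}(0)\geq w_*(1-6\alpha)-o(1)$.

The remaining time $t'$ consists of at most $T$ steps of length at most $1$. By Lemma~\ref{lem:gain}(a), Lemma~\ref{lem:kick} and the H\"older continuity of $W$,
\[
\E W_t\geq P_{t'}\E W_{t-t'}-CTN^{-\kappa/3}.
\]
Thus $\inf_{t\geq0}\E W_t(0)\geq(W(v)-\alpha)(1-6\alpha)-o(1)$. Let $s\downarrow0$ and then $\alpha\downarrow0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Start from independent colours with law $\rho$, and let $\tilde\pi_s$ be a weak limit point of the time averages of the law of $\eta_t$. It is translation invariant, and it is stationary because the process is Feller \citep[Proposition~I.1.8]{L85}. The function $\eta\mapsto W(u[\eta](0))$ is continuous. By Theorem~\ref{thm2}, its mean under $\tilde\pi_s$ tends to $W(\rho)=1$ as $s\downarrow0$.

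Let $\Omega$ be the set of configurations that contain all three colours. Outside $\Omega$ we have $W(u[\eta](0))=0$, so $\tilde\pi_s(\Omega)\to1$. A missing colour never reappears, so the process cannot enter $\Omega$. By stationarity it then almost surely does not leave $\Omega$ either. Hence, for small $s$, the measure $\pi_s=\tilde\pi_s(\,\cdot\mid\Omega)$ is stationary and translation invariant. Under a translation-invariant measure, a colour that is present almost surely occupies infinitely many sites. This proves (a).

The mean of $W(u[\eta](0))$ under $\pi_s$ also tends to $1$, and the continuous function $W$ attains its maximum $1$ only at $\rho$. So $u[\eta](0)\to\rho$ in probability. By translation invariance, $\pi_s(\eta(0)=i)$ is the mean of $u[\eta]_i(0)$. This proves (b).
\end{proof}

\end{document}
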